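\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}^d}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Sharp transition density estimates\\ for anisotropic jump processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matching upper and lower estimates are proved for the densities of L\'evy processes of stable, layered and tempered type, with no regularity assumption on the spectral measure. They rest on the fact that in $\R$ at most $d$ large jumps contribute to the density. We also prove the conjecture of Kassmann, Kim and Kumagai that the heat kernel of every nondegenerate symmetric stable process changes only by a bounded factor under bounded symmetric changes of the jump intensity.
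\end{abstract}

\section{Introduction}

This paper concerns L\'evy processes of stable, layered stable and tempered stable type, and symmetric Markov processes with comparable jumps. Sztonyk \cite{S} bounded the densities of such L\'evy processes from above by a radial function, determined by the decay of the L\'evy measure and the smoothness of its spectral measure. A radial bound cannot follow the density when the jumps are strongly anisotropic. Our aim is to find the density up to a constant factor, at all points and all times, without any smoothness assumption.

Let $X_t$ be a L\'evy process in $\R$ whose law $P_t$ has the Fourier transform $e^{-t\Phi}$, where $b\in\R$ and
\[
 \Phi(\xi)=\int\big(1-e^{i\xi\cdot y}+i\xi\cdot y\,\ind_{B(0,1)}(y)\big)\,\nu(dy)-i\xi\cdot b .
\]
We write $\approx$ when each side is at most a constant times the other. We assume that
\begin{equation}\label{nu}
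 \nu(A)\approx\int_\sph\int_0^\infty \ind_A(s\theta)\,s^{-1-\alpha}q(s)\phi(\theta,s)\,ds\,\mu(d\theta)
\end{equation}
for Borel sets $A$. Here $\alpha\in(0,2)$, $\mu$ is a finite measure on the unit sphere $\sph$, $q:[0,\infty)\to(0,1]$ is nonincreasing, $\phi$ is Borel, and for some positive constants $\kappa_1,\kappa_2,\kappa_3$,
\begin{equation}\label{qphi}
 q(s)\le\kappa_1q(2s),\qquad \kappa_2e^{-\kappa_3s}\le\phi(\theta,s)\le1 .
\end{equation}
We call $\phi$ \emph{log-convex} if $\log\phi(\theta,\cdot)$ is convex for every $\theta$. Being bounded, $\phi(\theta,\cdot)$ is then nonincreasing. The only condition we shall put on $\mu$ is that it is not carried by a closed half-sphere:
\begin{equation}\label{span}
 \mu\{\theta:\ \xi\cdot\theta>0\}>0,\qquad \xi\ne0 .
\end{equation}
For symmetric $\mu$ this just says that $\mu$ is nondegenerate, i.e., its support spans $\R$.

For $r>0$ let $\tilde\nu_r$ and $\bar\nu_r$ be the restrictions of $\nu$ to $B(0,r)$ and to its complement. Put
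\begin{gather*}
 b_r=b+\int y\,(\ind_{B(0,r)}-\ind_{B(0,1)})(y)\,\nu(dy),\qquad
 \Lambda_r(\lambda)=\int(e^{\lambda\cdot y}-1-\lambda\cdot y)\,\tilde\nu_r(dy),\\
 G^r_t(z)=\inf_{|\lambda|\le L}\frac{\exp(t\Lambda_r(\lambda)-\lambda\cdot z)}{\sqrt{\det (t\Lambda_r''(\lambda))}},
\end{gather*}
where $\Lambda_r''$ is the Hessian and $L$ is a constant. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{nu}, \eqref{qphi} and \eqref{span}. Then $P_t$ has a continuous density $p_t$, which satisfies the following estimates for all $x\in\R$.

{\rm(i)} Let $T>0$ and $h=t^{1/\alpha}$. For every sufficiently large $R$ and all $t\in(0,T]$,
\begin{equation}\label{small}
 p_t(x+tb_h)\approx h^{-d}\sum_{k=0}^{N}\frac{t^k}{k!}\,\bar\nu_h^{\,k*}\big(B(x,Rh)\big)
\end{equation}
with $N=\infty$. If $\phi$ is log-convex, then \eqref{small} holds with $N=d$. If $\phi\equiv1$ and $q(s)=(1+s)^{\alpha-\beta}$, where $\alpha\le\beta<2$, then it holds with $N=d$ also for all $t\ge1$ and $h=t^{1/\beta}$.

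{\rm(ii)} There are constants $L>0$ and $\eps\in(0,1)$ such that for $1\le r\le\eps\sqrt t$,
\begin{equation}\label{large}
 p_t(x+tb_r)\approx e^{-t|\bar\nu_r|}\sum_{k=0}^{N}\frac{t^k}{k!}\,G^r_t*\bar\nu_r^{\,k*}(x)
\end{equation}
with $N=\infty$. If $\phi$ is log-convex, then \eqref{large} holds with $N=d+\lfloor2C_*tr^{-\alpha}q(r)\rfloor$, where $C_*$ is the constant of Theorem~\ref{jumps}.
\end{theorem}

With $T=\eps^{-2}$ the two parts cover all $t>0$. If $q(s)=o(s^{\alpha-2})$ at infinity, then the choice $r=\eps\sqrt t$ gives $N=d$ for large $t$ as well. The series can be cut because of the next result, which is uniform in the endpoint of the path and holds for every $\mu$.

\begin{theorem}\label{jumps}
Assume \eqref{nu} and \eqref{qphi} with log-convex $\phi$. Let $N^r_t$ be the number of jumps of $X$ of length at least $r$ up to time $t$. There is a constant $C_*$ such that for all $t,r>0$, all integers $j\ge1$ and all Borel sets $A$,
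\[
 \mathbb P\big(N^r_t\ge d+j,\ X_t\in A\big)\le\Big(\frac{C_*\,t\,r^{-\alpha}q(r)}{j}\Big)^{j}P_t(A).
\]
\end{theorem}

The passage to Markov processes that are not translation invariant is left in \cite{S} as an open problem. We carry it out for symmetric processes.

\begin{theorem}\label{markov}
Let $\nu$ be symmetric and satisfy \eqref{nu}, \eqref{qphi} and \eqref{span} with log-convex $\phi$, and let $b=0$. Let $J(x,y)=J(y,x)$ be a Borel function with $\kappa^{-1}\le J\le\kappa$. Consider the Dirichlet form
\[
 \E_J(u,u)=\frac12\iint\big(u(x+y)-u(x)\big)^2J(x,x+y)\,\nu(dy)\,dx ,
\]
defined for those $u\in L^2(\R)$ for which it is finite. For every $t$ covered by Theorem~\ref{main}{\rm(i)} its semigroup has a kernel $p^J_t$, and
\[
 p^J_t(x,y)\approx p_t(y-x)\qquad\text{for almost all }(x,y).
\]
The constants depend on $J$ only through $\kappa$. In particular this holds for all $t>0$ if $\nu$ is the L\'evy measure of any nondegenerate symmetric $\alpha$-stable process.
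\end{theorem}

The last assertion was conjectured by Kassmann, Kim and Kumagai \cite{KKK}. Symmetry of $\nu$ is no loss there. A stable L\'evy measure comparable to a symmetric jump intensity is comparable to its symmetrization, and by \eqref{small} the two densities are comparable up to a shift.

The functions $\phi$ allowed in \cite{S} are nonincreasing, independent of $\theta$, and satisfy $\phi(u)\phi(v)\le c\,\phi(u+v)$. After normalization they satisfy \eqref{qphi}. We do not need the integral condition on $q$ and $\phi$ imposed there, nor the condition $\mu(B(\theta,\rho))\le c\rho^{\gamma-1}$. On the other hand, \cite{S} assumes only the upper bound in \eqref{nu}, together with a lower bound for $\operatorname{Re}\Phi$. Under these one-sided assumptions the upper bound in \eqref{small} persists (Corollary~\ref{domination}).

Section~\ref{examples} shows that in Theorem~\ref{main}(i) the number $d$ cannot be lowered, that \eqref{span} cannot be dropped, and that $N=d$ fails for some of the functions $\phi$ allowed in \cite{S}. Two cases are less explicit than one could wish. If \eqref{span} fails, we obtain only Theorem~\ref{jumps}. For purely exponential tempering and large $t$, the sum in \eqref{large} has of order $t^{1-\alpha/2}$ terms; Theorem~\ref{jumps} gives a sharp estimate with $d+1$ terms, but these involve the law of the small jumps.

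We now recall earlier work. Densities of anisotropic stable laws were estimated in \cite{PT,GH,Hi,W,BS}. Watanabe \cite{W} related their decay to the dimension of $\mu$, and found the exact orders for absolutely continuous and finitely supported $\mu$ and their mixtures. For $t\le1$ the main theorem of \cite{S} gives
\[
 p_t(x+tb_h)\le c\,t^{-d/\alpha}\min\big\{1,\ t^{1+\gamma/\alpha}|x|^{-\gamma-\alpha}q(|x|)\phi(|x|/4)\big\},
\]
and there is a similar bound with an additional term for $t>1$. Kaleta and Sztonyk extended this to more general L\'evy measures in \cite{KS1}. In \cite{KS2} they removed the factor $1/4$ for small times under a convolution condition, and characterized the two-sided small time bounds when $\nu$ has a density comparable to a radial nonincreasing function. The upper bounds of \cite{S,KS1,KS2} are all radial.

Closest to \eqref{small} are the compound kernel estimates of Knopova and Kulik \cite{KK} and Knopova \cite{Kn}. They involve the whole series of convolution powers, smoothed by an exponential kernel in the upper bound and by the indicator of a small ball in the lower bound, so the two bounds differ. That tail orders depend on the number of jumps needed to reach a set is familiar, see \cite{Hi,W,FS}. On the logarithmic scale, a principle of few big jumps for sums of stretched-exponential vectors is proved in \cite{GPT}.

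The conjecture of \cite{KKK} was known for the isotropic measure \cite{CK} (see also \cite{BL}), for the measure carried by the coordinate axes \cite{Xu,KKK} (see also \cite{KW}), and for finite unions of symmetric cones \cite{Kang}. The sharp upper bound in \cite{KKK} comes from a long self-improvement scheme, which our proof does not need.

We use several standard tools: the splitting into small and large jumps as in \cite{BS,S}, Cram\'er's change of measure, Meyer's decomposition \cite{M}, and Davies' method \cite{CKS}. The main new ingredient is the inequality between measures in Lemma~\ref{key}. Its proof eliminates a vector along a linear dependence, as in Carath\'eodory's theorem on convex hulls.

Section~\ref{prelim} fixes the notation. Section~\ref{bounded} deals with the small jumps. Section~\ref{big} deals with the large jumps and contains the proof of Theorem~\ref{jumps}. Theorems~\ref{main} and~\ref{markov} are proved in Sections~\ref{proof1} and~\ref{proof3}, and Section~\ref{examples} gives examples.

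\section{Decomposition of the semigroup}\label{prelim}

For a finite measure $\sigma$ we denote its mass by $|\sigma|$ and its convolution powers by $\sigma^{n*}$, with $\sigma^{0*}=\delta_0$. We put $e^\sigma=\sum_{n\ge0}\sigma^{n*}/n!$ and $E_L(y)=e^{-L|y|}$. Positive constants $c,C$ may change from line to line, and they never depend on $t$, $r$ or the space variables.

For a L\'evy measure $\eta$ with bounded support let $\pi_\eta$ be the centred law with the Fourier transform $\exp\int(e^{i\xi\cdot y}-1-i\xi\cdot y)\,\eta(dy)$, and let
\[
 \psi_\eta(\xi)=\int(1-\cos\xi\cdot y)\,\eta(dy).
\]
If $e^{-\psi_\eta}$ is integrable, then $\pi_\eta$ has a continuous density $g_\eta\le(2\pi)^{-d}\int e^{-\psi_\eta}$. For every $r>0$,
\begin{equation}\label{split}
 P_t=\tilde P^r_t*\bar P^r_t*\delta_{tb_r},\qquad \tilde P^r_t=\pi_{t\tilde\nu_r},\qquad \bar P^r_t=e^{-t|\bar\nu_r|}e^{t\bar\nu_r}.
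\end{equation}
The $k$-th term of the series $e^{t\bar\nu_r}$ corresponds to the event $N^r_t=k$.

Except in Section~\ref{big} we assume \eqref{span}. We call $t$ \emph{admissible} if it is covered by Theorem~\ref{main}(i). For such $t$ we take $h$ as there and rescale $\nu$ to $\nu^t(A)=t\nu(hA)$.

If $t\le T$ and $h=t^{1/\alpha}$, then $\nu^t$ has the form \eqref{nu} with $q(hs)\phi(\theta,hs)$ in place of $q\phi$. If $t\ge1$ and $h=t^{1/\beta}$, it has this form with $(h^{-1}+s)^{\alpha-\beta}$ in place of $q\phi$. By \eqref{qphi}, $q$ decays at most polynomially. Hence, uniformly in admissible $t$,
\begin{gather}
 th^{-\alpha}q(h)\le1,\qquad \int_{|y|<1}|y|^2\,\nu^t(dy)\le C,\qquad \nu^t\big(B(0,u)^c\big)\le Cu^{-\alpha}\quad(u\ge1),\label{up}\\
 \nu^t(A)\ge c\int_\sph\int_0^\infty\ind_A(s\theta)\,s^{-1-\alpha}e^{-Cs}\,ds\,\mu(d\theta).\label{down}
\end{gather}
We have $1-\cos u\ge u^2/3$ for $|u|\le1$, and $\int(\xi\cdot\theta)^2\mu(d\theta)\ge c|\xi|^2$. Restricting \eqref{down} to $s<1\wedge|\xi|^{-1}$ we get
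\begin{equation}\label{symbol}
 \int_{|y|<1}(1-\cos\xi\cdot y)\,\nu^t(dy)\ge c\,(|\xi|^2\wedge|\xi|^\alpha).
\end{equation}
We may assume $T\ge1$, so this applies to $\nu^1=\nu$. Thus all $P_t$ and $\tilde P^r_t$ have bounded continuous densities $p_t$ and $\tilde p^r_t$.

For admissible $t$ let $\bar\nu$ be the restriction of $\nu^t$ to $B(0,1)^c$. Let $\bar\pi=e^{-|\bar\nu|}e^{\bar\nu}$, and let $g=g_\eta$ for $\eta=\ind_{B(0,1)}\nu^t$. By \eqref{split},
\[
 f(x):=h^dp_t(hx+tb_h)=g*\bar\pi(x).
\]
By \eqref{up}, $|\bar\nu|\le C$, $\int|y|^2g(y)\,dy\le C$, and the densities $f$ form a tight family.

\section{L\'evy measures with bounded support}\label{bounded}

Let $\eta$ have bounded support. Put $\Lambda(\lambda)=\int(e^{\lambda\cdot y}-1-\lambda\cdot y)\,\eta(dy)$ and $\eta_\lambda(dy)=e^{\lambda\cdot y}\eta(dy)$. The covariance matrix of $\pi_{\eta_\lambda}$ is $\Lambda''(\lambda)$. When the densities exist, a comparison of Fourier transforms gives Cram\'er's identity
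\begin{equation}\label{cramer}
 g_\eta(z)=e^{\Lambda(\lambda)-\lambda\cdot z}\,g_{\eta_\lambda}\big(z-\nabla\Lambda(\lambda)\big).
\end{equation}
The first lemma is a weak form of the estimates in \cite{S}.

\begin{lemma}\label{tail}
Fix $M\ge1$ and $L>0$. If $t$ is admissible and $\eta=\ind_{B(0,M)}\nu^t$, then $g_\eta\le C(M,L)E_L$.
\end{lemma}

\begin{proof}
Use \eqref{cramer} with $|\lambda|=L$ and $\lambda\cdot z=L|z|$. By \eqref{up}, $\Lambda(\lambda)\le C(M,L)$. By \eqref{symbol}, $\psi_{\eta_\lambda}(\xi)\ge ce^{-L}(|\xi|^2\wedge|\xi|^\alpha)$, so $g_{\eta_\lambda}\le C(L)$.
\end{proof}

For large times we need a local limit theorem with no upper bound on the covariance.

\begin{lemma}\label{llt}
There are constants $H_0,c,C$, depending only on $d$ and $\alpha$, with the following property. Let $\eta$ be carried by $B(0,1)$, let $\Sigma=\int yy^{T}\eta(dy)$, and suppose that $\psi_\eta(\xi)\ge H(|\xi|^2\wedge|\xi|^\alpha)$ with $H\ge H_0$. Then
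\[
 c\,\ind_{B(0,1)}\le\sqrt{\det\Sigma}\;g_\eta\le C .
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi_\eta$. For $|\xi|\le1$ we have $\frac13\xi\cdot\Sigma\xi\le\psi(\xi)\le\frac12\xi\cdot\Sigma\xi$, so $\Sigma\ge2HI$.

Tile $\R$ by the closed cubes $Q_j$ of diameter $1$ centred at $j/\sqrt d$, $j\in\mathbb Z^d$. Let $\xi_j$ minimize $\psi$ on $Q_j$. The function $\sqrt{2\psi(\xi)}=\|1-e^{i\xi\cdot y}\|_{L^2(\eta)}$ is even and subadditive, so $\psi(\xi-\xi_j)\le4\psi(\xi)$ for $\xi\in Q_j$. Hence on $Q_j$,
\[
 \psi(\xi)\ge\tfrac12\psi(\xi_j)+\tfrac1{24}(\xi-\xi_j)\cdot\Sigma(\xi-\xi_j).
\]
Since $\psi(\xi_j)\ge cH|j|^\alpha$, we obtain
\[
 \sqrt{\det\Sigma}\int_{Q_j}e^{-\psi}\le Ce^{-cH|j|^\alpha}.
\]
Summing over $j$ gives the upper bound. It also shows that the cubes with $j\ne0$ contribute $o(1)$ to the inversion formula for $\sqrt{\det\Sigma}\,g_\eta(z)$ as $H\to\infty$.

On $Q_0$ substitute $\xi=\Sigma^{-1/2}u$. The new domain contains the ball $|u|\le c\sqrt H$, and the integrand has modulus at most $e^{-|u|^2/3}$. By Taylor's formula, for $|z|\le1$ its exponent differs from $-|u|^2/2$ by at most $(|u|+|u|^3)/\sqrt H$. Therefore $\sqrt{\det\Sigma}\,g_\eta(z)\to(2\pi)^{-d/2}$ as $H\to\infty$, uniformly in $\eta$ and $|z|\le1$.
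\end{proof}

\begin{lemma}\label{saddle}
For every $L>0$ there are $\eps\in(0,1)$ and $C$ such that for $1\le r\le\eps\sqrt t$,
\[
 C^{-1}\tilde p^r_t\le G^r_t\le C\,\tilde p^r_t*E_L .
\]
\end{lemma}

\begin{proof}
Let $\eta=t\tilde\nu_r$, so that $\Lambda=t\Lambda_r$, and let $|\lambda|\le L$. By \eqref{symbol} for $\nu$,
\[
 \psi_{\eta_\lambda}(\xi/r)\ge ce^{-L}t\,\big(|\xi/r|^2\wedge|\xi/r|^\alpha\big)\ge ce^{-L}\eps^{-2}\big(|\xi|^2\wedge|\xi|^\alpha\big).
\]
For small $\eps$, Lemma~\ref{llt} applies to the image of $\eta_\lambda$ under $y\mapsto y/r$. It gives
\[
 c\,\ind_{B(0,1)}\le\sqrt{\det\Lambda''(\lambda)}\;g_{\eta_\lambda}\le C .
\]
The upper bound and \eqref{cramer} yield $\tilde p^r_t\le CG^r_t$.

Now fix $z$, let $\lambda$ minimize $\Lambda(\lambda)-\lambda\cdot z$ over $|\lambda|\le L$, and put $z_0=\nabla\Lambda(\lambda)$. Either $z=z_0$, or $|\lambda|=L$ and $z-z_0$ is a positive multiple of $\lambda$. In both cases $\lambda\cdot(z-z_0)=L|z-z_0|$. By the lower bound and \eqref{cramer},
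\[
 G^r_t(z)\le\frac{e^{\Lambda(\lambda)-\lambda\cdot z_0}}{\sqrt{\det\Lambda''(\lambda)}}\,e^{-L|z-z_0|}
 \le C\int_{B(z_0,1)}\tilde p^r_t(w)\,e^{-L|z-w|}\,dw .\qedhere
\]
\end{proof}

\section{Large jumps}\label{big}

In this section $\mu$ is an arbitrary finite measure on $\sph$. We start with an inequality on an interval.

\begin{lemma}\label{line}
Let $a,a'>0$, let $W:[0,1]\to(0,\infty)$ be log-convex, and put
\[
 w(u)=(1+au)^{-1-\alpha}\big(1+a'(1-u)\big)^{-1-\alpha}W(u).
\]
Then $\int_0^1w(u)\,du\le72M/\alpha$, where $M=\max\{w(0)/a,\ w(1)/a'\}$.
\end{lemma}

\begin{proof}
By log-convexity,
\[
 W(u)\le W(0)^{1-u}W(1)^u\le M\,\big[a(1+a')^{1+\alpha}\big]^{1-u}\big[a'(1+a)^{1+\alpha}\big]^{u}.
\]
Let $u\le1/2$. Since $1+a'(1-u)\ge(1+a')/2$, the factors containing $a'$ in the resulting bound for $w(u)$ have product at most
\[
 2^{1+\alpha}(a')^u(1+a')^{-(1+\alpha)u}\le8 .
\]
The inequality of means gives $a^{1-u}(1+a)^u\le a+u$. Bernoulli's inequality gives $(1+a)^{\alpha u}\le(1+2au)^{\alpha/2}\le2(1+au)^{\alpha/2}$. Thus
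\[
 w(u)\le16M(a+u)(1+au)^{-1-\alpha/2},
\]
and $\int_0^{1/2}w\le16M(2/\alpha+1/8)\le36M/\alpha$. The other half of the interval is symmetric.
\end{proof}

\begin{lemma}\label{key}
Let $r>0$ and let $Q:\sph\times[0,\infty)\to(0,Q_0]$ be Borel and log-convex. Define
\[
 \sigma(A)=\int_\sph\int_0^\infty\ind_A(s\theta)\,(r+s)^{-1-\alpha}Q(\theta,s)\,ds\,\mu(d\theta).
\]
Then
\begin{equation}\label{cara}
 \sigma^{(d+1)*}\le m\,\sigma^{d*}
\end{equation}
with $m=72(d+1)\alpha^{-1}|\mu|\,Q_0\,r^{-\alpha}$.
\end{lemma}

\begin{proof}
Fix $\theta_0,\dots,\theta_d\in\sph$ and a Borel set $A$. On the orthant $O=[0,\infty)^{d+1}$ put
\[
 w(s)=\prod_{k=0}^d(r+s_k)^{-1-\alpha}Q(\theta_k,s_k),\qquad F(s)=\ind_A\Big(\sum_{k=0}^ds_k\theta_k\Big).
\]
There is a unit vector $v\in\mathbb R^{d+1}$ with $\sum v_k\theta_k=0$, and we may assume that it has a positive coordinate. The function $F$ is constant on lines parallel to $v$.

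If such a line meets the interior of $O$, then it intersects $O$ in a segment or half-line $\{s+uv:0\le u\le\ell\}$, $0<\ell\le\infty$. Its initial point has $s_i=0$ for some $i$ with $v_i>0$.

Suppose that $\ell<\infty$. The endpoint $s'=s+\ell v$ has $s'_j=0$ for some $j$ with $v_j<0$. The function $u\mapsto w(s+\ell uv)$ on $[0,1]$ has the form required in Lemma~\ref{line}, with $a=v_i\ell/r$ and $a'=|v_j|\ell/r$, because all the remaining factors are log-convex. Hence
\[
 \int_0^\ell w(s+uv)\,du\le\frac{72r}{\alpha}\Big(\frac{w(s)}{|v_i|}+\frac{w(s')}{|v_j|}\Big).
\]
If $\ell=\infty$, then all $v_k\ge0$, and monotonicity gives $w(s+uv)\le w(s)(1+v_iu/r)^{-1-\alpha}$. So the same inequality holds without the second term.

We multiply by $F$ and integrate over all the lines, with respect to the Lebesgue measure on $v^\perp$. For $v_i\ne0$ the orthogonal projection of the face $O_i=O\cap\{s_i=0\}$ to $v^\perp$ is injective and has Jacobian $|v_i|$. Each face contains only initial points or only endpoints. Therefore
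\[
 \int_OFw\,ds\le\frac{72r}{\alpha}\sum_{i=0}^d\int_{O_i}Fw\,\prod_{k\ne i}ds_k .
\]
This inequality no longer involves $v$. On $O_i$ the $i$-th factor of $w$ is at most $Q_0r^{-1-\alpha}$, and $F$ does not depend on $\theta_i$. Integration with respect to $\mu(d\theta_0)\cdots\mu(d\theta_d)$ gives \eqref{cara}.
\end{proof}

\begin{corollary}\label{absorb}
Let $P$ be an infinitely divisible law whose L\'evy measure dominates a finite measure $\sigma$ satisfying \eqref{cara}. Then
\[
 P*\sigma\le(d+me^m)P,\qquad P*\sigma^{(d+j)*}\le d!\,m^je^mP,\quad j\ge1 .
\]
\end{corollary}

\begin{proof}
The measure $e^\sigma$ is a convolution factor of $P$, so it suffices to prove the inequalities with $e^\sigma$ in place of $P$. By \eqref{cara},
\[
 \sigma^{(d+n)*}\le m^n\sigma^{d*}\le d!\,m^ne^\sigma,\qquad n\ge0 .
\]
Taking $n=j+k$, dividing by $k!$ and summing over $k\ge0$ gives the second inequality. For the first one we use $(d+n-1)!\ge d!\,(n-1)!$ and get
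\[
 \sigma*e^\sigma\le d\,e^\sigma+\sum_{n\ge1}\frac{\sigma^{(d+n)*}}{(d+n-1)!}\le(d+me^m)\,e^\sigma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jumps}]
We first replace $q$ by a log-convex function. For $s>0$ let
\[
 \hat q(s)=\int_0^\infty e^{-v}q(s/v)\,dv=\int_0^\infty se^{-su}q(1/u)\,du .
\]
Since $q(1/u)$ is nondecreasing, integration by parts shows that $\hat q$ is the Laplace transform of a positive measure. So $\hat q$ is nonincreasing and log-convex. We have $q(s/v)\le q(s)$ for $v\le1$, and $q(s)\le q(s/v)\le\kappa_1v^{\log_2\kappa_1}q(s)$ for $v\ge1$. Hence $\hat q\approx q$.

Let $\sigma$ be the measure of Lemma~\ref{key} with $Q(\theta,s)=c_0\,t\,\hat q(r+s)\phi(\theta,s)$. If the constant $c_0$ is small, then $\sigma\le t\nu$. For $s\ge r$ we have $r+s\le2s$, so \eqref{qphi} yields a constant $C_0\ge1$ such that
\begin{equation}\label{sandwich}
 t\bar\nu_r\le C_0\sigma .
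\end{equation}
Moreover, \eqref{cara} holds with $m=Ctr^{-\alpha}q(r)$.

Put $n=d+j$. Since $k!\ge n!\,(k-n)!$, we have
\[
 \sum_{k\ge n}\frac{(t\bar\nu_r)^{k*}}{k!}\le\frac{(t\bar\nu_r)^{n*}}{n!}*e^{t\bar\nu_r}.
\]
By \eqref{split}, \eqref{sandwich} and Corollary~\ref{absorb},
\[
 \mathbb P(N^r_t\ge n,\ X_t\in A)\le\frac{C_0^n}{n!}\,P_t*\sigma^{n*}(A)\le\frac{C_0^{d+j}m^je^m}{j!}\,P_t(A).
\]
If $m\le j$, the last factor in front of $P_t(A)$ is at most $(e^2C_0^{d+1}m/j)^j$. If $m>j$, the bound with this factor is trivial.
\end{proof}

The first inequality of Corollary~\ref{absorb}, applied to the same $\sigma$ with $r=h$, gives one more estimate. By \eqref{sandwich} and \eqref{up}, if \eqref{span} holds and $\phi$ is log-convex, then for admissible $t$,
\begin{equation}\label{onejump}
 f*\bar\nu\le Cf .
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{proof1}

Let $\tau(A)=\int_\sph\int_0^1\ind_A(s\theta)\,ds\,\mu(d\theta)$. The next lemma is where we use the full strength of \eqref{span}.

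\begin{lemma}\label{fill}
There are $n\in\mathbb N$ and $\rho,c>0$ such that $\tau^{(nj)*}(dy)\ge c^j\,\ind_{B(0,j\rho)}(y)\,dy$ for all $j\ge1$.
\end{lemma}

\begin{proof}
By \eqref{span} and compactness, there are $\theta_1,\dots,\theta_n\in\supp\mu$ such that every $\xi\ne0$ has $\xi\cdot\theta_i>0$ for some $i$. The convex cone generated by these vectors is then $\R$. It contains $-\sum\theta_i$, so $\sum s_i^0\theta_i=0$ for some $s^0\in(0,1)^n$. We may assume that $\theta_1,\dots,\theta_d$ is a basis.

Let $\theta_i'$ be close to $\theta_i$ for all $i$, let $s_i$ be close to $s_i^0$ for $i>d$, and let $|y|<2\rho$ with $\rho$ small. Then the equation $\sum s_i\theta_i'=y$ has a unique solution $(s_1,\dots,s_d)$, and it lies in $(0,1)^d$. So the image of the Lebesgue measure on $(0,1)^n$ under $s\mapsto\sum s_i\theta_i'$ has a density at least $c$ on $B(0,2\rho)$. Integrating over $\theta'$ we get $\tau^{n*}\ge c\,\ind_{B(0,2\rho)}\,dy$.

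The general case follows by induction, since $\ind_{B(0,j\rho)}*\ind_{B(0,2\rho)}\ge c\,\ind_{B(0,(j+1)\rho)}$.
\end{proof}

\begin{lemma}\label{harnack}
There is $L_0>0$ such that, with $E=E_{L_0}$ and for all admissible $t$,
\[
 f*E\le Cf,\qquad f\approx E*\bar\pi .
\]
In particular $cE\le f\le C$, and $f(x+z)\le Ce^{L_0|z|}f(x)$ for all $x,z\in\R$.
\end{lemma}

\begin{proof}
By \eqref{down}, $\nu^t$ dominates the measure $\sigma$ of Lemma~\ref{key} with $r=1$ and $Q(\theta,s)=ce^{-Cs}$. We have $\sigma\ge c\tau$, so Corollary~\ref{absorb} gives $f*\tau\le Cf$. This holds at every point, by continuity.

Iterating and using Lemma~\ref{fill}, we get $f*\ind_{B(0,j\rho)}\le C^jf$ for $j\ge1$. Since
\[
 E_L\le\sum_{j\ge1}e^{-L(j-1)\rho}\,\ind_{B(0,j\rho)},
\]
the first assertion holds for large $L_0$.

Next, $E*g\ge E\int e^{-L_0|y|}g(y)\,dy\ge cE$, because $g$ has a bounded second moment. Thus $E*\bar\pi\le C\,E*f\le Cf$. Conversely, $f=g*\bar\pi\le C\,E*\bar\pi$ by Lemma~\ref{tail}. The remaining assertions follow from $\bar\pi\ge c\,\delta_0$ and $E(x+z)\le e^{L_0|z|}E(x)$.
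\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Let $F_N=\sum_{k=0}^N\bar\nu^{\,k*}/k!$. After scaling, \eqref{small} reads $f(x)\approx F_N(B(x,R))$. We have $F_N\le C\bar\pi$ and $\ind_{B(0,R)}\le e^{L_0R}E$, so the lower bound for $f$ follows from Lemma~\ref{harnack}.

For the upper bound we first show that
\begin{equation}\label{fast}
 f\le C\,E_{2L_0}*F_N .
\end{equation}
For $N=\infty$ this follows from Lemma~\ref{tail} with $M=1$.

Let $\phi$ be log-convex and $N=d$. Fix $M\ge1$ with $C_*M^{-\alpha}\le1/2$, and put $r=Mh$. By \eqref{up}, $C_*tr^{-\alpha}q(r)\le1/2$. By Theorem~\ref{jumps}, the terms of \eqref{split} with at most $d$ large jumps add up to at least $P_t/2$. With $\eta=\ind_{B(0,M)}\nu^t$ this means
\[
 f(x)\le2\sum_{k=0}^d\frac1{k!}\,g_\eta*\big(\ind_{B(0,M)^c}\nu^t\big)^{k*}(x-v),\qquad v=\int_{1\le|y|<M}y\,\nu^t(dy).
\]
Here $|v|\le C$ and $\ind_{B(0,M)^c}\nu^t\le\bar\nu$, so Lemma~\ref{tail} gives \eqref{fast}.

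Now $E_{2L_0}\le\ind_{B(0,R)}+e^{-L_0R}E$. By \eqref{fast} and Lemma~\ref{harnack},
\[
 f(x)\le CF_N(B(x,R))+Ce^{-L_0R}f(x),
\]
where $C$ does not depend on $R$. For large $R$ the last term is absorbed by the left side.

(ii) Take $L=L_0$, and take $\eps$ from Lemma~\ref{saddle}. The condition $1\le r\le\eps\sqrt t$ forces $t>1$. Lemma~\ref{harnack} gives $p_1*E_L\le Cp_1$. Since $p_t=p_1*P_{t-1}$, also $p_t*E_L\le Cp_t$, with the same constant. By \eqref{split} and Lemma~\ref{saddle},
\[
 p_t(x+tb_r)\le C\,G^r_t*\bar P^r_t(x)\le C\,(p_t*E_L)(x+tb_r)\le Cp_t(x+tb_r).
\]
This is \eqref{large} for $N=\infty$, and it implies the lower bound for $p_t$ for every $N$.

Finally, let $\phi$ be log-convex and let $N$ be as in the theorem. Then $j=N+1-d>2C_*tr^{-\alpha}q(r)$. By Theorem~\ref{jumps}, the terms of \eqref{split} with at most $N$ large jumps add up to at least $P_t/2$. Applying $\tilde p^r_t\le CG^r_t$ to these terms gives the upper bound.
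\end{proof}

We record the version with one-sided assumptions, as in \cite{S}. In it \eqref{span} can always be arranged by enlarging $\mu$.

\begin{corollary}\label{domination}
Let $\nu_*$ satisfy \eqref{nu}, \eqref{qphi} and \eqref{span}. Let $\nu\le\nu_*$ be a L\'evy measure with $\operatorname{Re}\Phi(\xi)\ge c(|\xi|^\alpha\wedge|\xi|^\beta)$. Here $\beta\in[\alpha,2]$ is arbitrary for $t\le T$, and is the exponent in $q$ in the last case of Theorem~\ref{main}{\rm(i)}. Then the upper bound in \eqref{small} holds, with $\nu_*$ in place of $\nu$ on the right side.
\end{corollary}

\begin{proof}
The bounds \eqref{up} hold for $\nu$. The left side of \eqref{symbol} is at least $t\operatorname{Re}\Phi(\xi/h)-C\ge c|\xi|^\alpha-C$, which suffices for Lemma~\ref{tail}. Marking the objects associated with $\nu_*$ by a star, we get $f\le C\,E*\bar\pi\le C\,E*\bar\pi_*\le Cf_*$. Now apply Theorem~\ref{main}(i) to $\nu_*$.
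\end{proof}

\section{Proof of Theorem~\ref{markov}}\label{proof3}

We replace $\nu$ by $\nu^t$ and $J(x,y)$ by $J(hx,hy)$. The claim becomes $p^J_1(x,y)\approx f(y-x)$, with constants independent of the admissible $t$. Note that $f$ is even.

The form $\E_J$ is comparable to the translation invariant form $\E_1$ with coefficient $1$, so it is a regular Dirichlet form. Let $T^J_s$ be its semigroup. Since $T^J_s=T^{sJ}_1$, an estimate proved at time $1$ for every $\kappa$ holds uniformly for $s$ in compact subsets of $(0,\infty)$.

For operators on $L^2(\R)$ we write $A\le B$ if $Au\le Bu$ for all $u\ge0$. This order is preserved by taking adjoints and by composing with positivity preserving operators. Let $Ku=f*u$.

We shall use Meyer's decomposition in the following form. Let $J=J'+J''$ with nonnegative symmetric summands, and suppose that
\[
 V(x)=\int J''(x,x+y)\,\nu^t(dy)\le V_0<\infty .
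\]
Then $Su(x)=\int u(x+y)J''(x,x+y)\,\nu^t(dy)$ is bounded and self-adjoint, and $\E_J(u,u)=\E_{J'}(u,u)+\langle Vu-Su,u\rangle$. Write $T'_s=T^{J'}_s$. By Trotter's formula the semigroup of $\E_{J'}+V$ lies between $e^{-V_0s}T'_s$ and $T'_s$. The perturbation series in $S$ therefore gives
\begin{equation}\label{dyson}
 e^{-V_0s}\sum_{n\ge0}U_n(s)\le T^J_s\le\sum_{n\ge0}U_n(s),\qquad
 U_n(s)=\int T'_{s_0}ST'_{s_1}\cdots ST'_{s_n}\,ds_1\cdots ds_n .
\end{equation}
The integral is over the simplex $s_i\ge0$, $s_0+\dots+s_n=s$, of volume $s^n/n!$.

\begin{lemma}\label{upper}
$T^J_1\le CK$. Thus $T^J_1$ has a kernel, and $p^J_1(x,y)\le Cf(y-x)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $J'(x,y)=J(x,y)\ind_{\{|x-y|<1\}}$. By \eqref{symbol},
\[
 \E_{J'}(u,u)+\|u\|_2^2\ge c\int|\xi|^\alpha|\hat u(\xi)|^2\,d\xi ,
\]
which implies the Nash inequality
\[
 \|u\|_2^{2+2\alpha/d}\le C\big(\E_{J'}(u,u)+\|u\|_2^2\big)\|u\|_1^{2\alpha/d}.
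\]
By \cite[Theorem 3.25]{CKS}, $T'_s$ then has a kernel $p'_s$, and for $s\le1$ and every compactly supported Lipschitz function $\chi$,
\[
 p'_s(x,y)\le Cs^{-d/\alpha}\exp\big(-|\chi(x)-\chi(y)|+CsD(\chi)\big)\quad\text{a.e.},
\]
where
\[
 D(\chi)=\max_\pm\ \sup_x\int\big(e^{\pm(\chi(x+y)-\chi(x))}-1\big)^2J'(x,x+y)\,\nu^t(dy).
\]
If $\chi$ has Lipschitz constant $\lambda$, then $D(\chi)\le C\lambda^2e^{2\lambda}\le Ce^{3\lambda}$ by \eqref{up}. We take $\chi=\lambda(\ell-|\cdot-x_0|)_+$ with rational $\ell$ and $x_0$, and make the usual choice $\lambda=L_0+1+\frac13\log(1/s)$. This gives
\[
 p'_s(x,y)\le Cs^{-d/\alpha+|x-y|/3}\,e^{-(L_0+1)|x-y|},\qquad 0<s\le1 .
\]

We draw two conclusions. First, since $E\le Cf$,
\begin{equation}\label{smooth}
 T'_s\le Cs^{-d/\alpha}K .
\end{equation}
Second, $\int p'_s(x,y)e^{L_0|x-y|}\,dy\le C$ uniformly in $s\le1$. To see this, use the kernel bound for $|x-y|\ge3d/\alpha$, and $\int p'_s(x,y)\,dy\le1$ for the remaining $y$.

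By Lemma~\ref{harnack}, $Ku(y)\le Ce^{L_0|x-y|}Ku(x)$ for $u\ge0$. Hence $T'_sK\le CK$. By \eqref{onejump}, $SK\le CK$. Taking adjoints we also get $KT'_s\le CK$ and $KS\le CK$.

In the product defining $U_n(1)$, some $s_i$ is at least $1/(n+1)$. We apply \eqref{smooth} to this factor and absorb all the other factors into $K$, one at a time. We obtain
\[
 U_n(1)\le\frac{C^{n+1}(n+1)^{d/\alpha}}{n!}\,K ,
\]
and the lemma follows from \eqref{dyson}.
\end{proof}

For the lower bound we use another splitting. Let $\check\tau$ be the reflection of $\tau$, and let $\sigma=c_0(\tau+\check\tau+\bar\nu)$. By \eqref{down} and symmetry we can choose the constant $c_0$ so that $\sigma\le\nu^t/(2\kappa)$. Let $w$ be an even version of $d\sigma/d\nu^t$ with $0\le w\le1/(2\kappa)$. From now on
\[
 J''(x,y)=w(y-x),\qquad J'=J-J'' .
\]
Then $Su=\sigma*u$, $V=|\sigma|\le C$, and $J'$ satisfies the assumptions of the theorem with $2\kappa$ in place of $\kappa$.

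We also need that $T^J_s$ is conservative. This follows from \cite{GHM}: a regular symmetric jump Dirichlet form on $L^2(\R)$ is conservative if its jump kernel integrates $1\wedge|x-y|^2$ boundedly in $x$.

\begin{lemma}\label{near}
For every $R>0$ there is $c>0$ such that $p^J_1(x,y)\ge c$ for almost all $(x,y)$ with $|x-y|<R$.
\end{lemma}

\begin{proof}
Let $\varphi_1,\varphi_2\in L^2$ be probability densities carried by a ball $B(x_0,R)$. It suffices to show that $\langle T^J_1\varphi_1,\varphi_2\rangle\ge c$. For $s\in(0,1/2]$ put $u_i=T^J_{(1-s)/2}\varphi_i$, so that
\[
 \langle T^J_1\varphi_1,\varphi_2\rangle=\langle T^J_su_1,u_2\rangle .
\]
The constants below do not depend on $s$.

Lemma~\ref{upper} gives $u_i\le Cf*\varphi_i$, so $\|u_i\|_2\le C$. By the spectral theorem and the same lemma, $\E_J(u_i,u_i)\le C\|T^J_{1/8}\varphi_i\|_2^2\le C$. By conservativeness $\int u_i=1$. By the tightness of $f$ there is a constant $R'$ with $\int_{B(x_0,R')}u_i\ge1/2$. By Lemma~\ref{fill} there is a fixed $n$ with $\sigma^{n*}\ge c\,\ind_{B(0,2R')}\,dy$. Therefore
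\[
 \langle S^nu_1,u_2\rangle\ge c_1>0 .
\]

Since $S$ is a convolution and $\E_{J'}\approx\E_1$, we have $\E_{J'}(S^ku_1,S^ku_1)\le C$ for $k\le n$. The spectral theorem gives $\|T'_su-u\|_2^2\le s\,\E_{J'}(u,u)$. Now
\[
 T'_{s_0}S\cdots ST'_{s_n}u_1-S^nu_1=\sum_{k=0}^n(T'_{s_0}S)\cdots(T'_{s_{k-1}}S)\,(T'_{s_k}-I)\,S^{n-k}u_1 ,
\]
so this difference has $L^2$ norm at most $C\sqrt s$ when $s_0+\dots+s_n=s$. By \eqref{dyson},
\[
 \langle T^J_su_1,u_2\rangle\ge e^{-|\sigma|s}\,\frac{s^n}{n!}\,\big(c_1-C\sqrt s\big).
\]
We finish by fixing a small $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{markov}]
The upper bound is Lemma~\ref{upper}. For the lower bound take $R$ as in Theorem~\ref{main}(i). By Lemma~\ref{near} applied to $J'$, for $s\in[1/(2d+2),1]$ the operator $T'_s$ dominates the convolution with $c\,\ind_{B(0,R)}$. Also, $S$ dominates the convolution with $c_0\bar\nu$.

For $k\le d$ we restrict the integral defining $U_k(1)$ to the set where all $s_i\ge1/(2d+2)$. Since the $(k+1)$-fold convolution of $\ind_{B(0,R)}$ is at least $c\,\ind_{B(0,R)}$, we get from \eqref{dyson} and Theorem~\ref{main}(i) that
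\[
 p^J_1(x,y)\ge c\sum_{k=0}^d\bar\nu^{\,k*}\big(B(y-x,R)\big)\ge cf(y-x)\quad\text{a.e.}\qedhere
\]
\end{proof}

\section{Examples}\label{examples}

\subsection{Stable processes}

Let $q\equiv\phi\equiv1$. The shift by $b$ can be removed by Lemma~\ref{harnack}, and we obtain the following.

\begin{corollary}
The density of every $\alpha$-stable law on $\R$ whose spectral measure is not carried by a closed half-sphere satisfies, for large $R$,
\[
 p_1(x)\approx\sum_{k=0}^d\bar\nu_1^{\,k*}\big(B(x,R)\big),\qquad x\in\R .
\]
\end{corollary}

The number $d$ cannot be lowered. If $\mu$ consists of atoms at $\pm e_1,\dots,\pm e_d$, then the terms with $k<d$ vanish at $x=(s,\dots,s)$ for $s>R$, while $p_1(x)>0$.

Condition \eqref{span} cannot be dropped. Let $\mu$ be nondegenerate with $e\cdot\theta\ge0$ on its support, where $|e|=1$. For $\alpha\ge1$ the variable $e\cdot X_1$ is unbounded below \cite[Theorem 24.10]{Sato}, but the sum vanishes for $e\cdot x<-R$. For $\alpha<1$ this variable is bounded below, but the sum is at least $1$ on the arbitrarily large ball $B(0,R)$.

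\subsection{Layered stable processes}

These processes \cite{HK} correspond to $\phi\equiv1$ and $q(s)=(1+s)^{\alpha-\beta}$. For $\alpha\le\beta<2$, both \eqref{small} with $N=d$ and Theorem~\ref{markov} hold for all $t>0$.

For $\beta>2$ take $r=\eps\sqrt t$. Then $tr^{-\alpha}q(r)\to0$ and $t|\bar\nu_r|\to0$ as $t\to\infty$. So for all large $t$,
\begin{equation}\label{dterms}
 p_t(x+tb_r)\approx\sum_{k=0}^dt^k\,G^r_t*\bar\nu_r^{\,k*}(x),\qquad x\in\R .
\end{equation}
The remaining times are covered by \eqref{small} with $N=d$.

\subsection{Tempered stable processes}

In Rosi\'nski's class \cite{R} one has $q\equiv1$, and $\phi(\theta,\cdot)$ is completely monotone, hence log-convex. The proof of Theorem~\ref{jumps} uses the lower bound for $\phi$ in \eqref{qphi} only through $\phi>0$, so that theorem applies to the whole class. Under \eqref{qphi} and \eqref{span} we also get \eqref{small} with $N=d$ on bounded time intervals, and Theorem~\ref{markov} in the symmetric case.

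For $q(s)=(1+s)^{-a}$ with $a>2-\alpha$ and $\phi(s)=e^{-s}$, estimate \eqref{dterms} holds for large $t$. It also holds for the tempering factor $e^{-s^\delta}$, $0<\delta<1$. Indeed, this factor is comparable to $q\phi$ with $q(s)=(1+s)^{-2}$ and $\phi(s)=c(s+s_0)^2e^{-(s+s_0)^\delta}$, and this $\phi$ is log-convex when $s_0$ is large.

For $q\equiv1$ and $\phi(s)=e^{-s}$, estimate \eqref{large} holds with $r=\eps\sqrt t$ and $N\le d+Ct^{1-\alpha/2}$.

\subsection{A tempering function that is not log-convex}

We show that the condition $\phi(u)\phi(v)\le\phi(u+v)$ of \cite{S} does not allow $N=d$ in \eqref{small}. Let $d=2$ and $q\equiv1$. Let $\mu$ have unit atoms at $\pm\theta_1,\pm\theta_2,\pm\theta_3$, where
\[
 \theta_1=(1,0),\qquad\theta_2=(0,1),\qquad\theta_3=(3/5,4/5).
\]
Let $\zeta(u)$ be the minimum of $3$ and ten times the length of $[0,u]\cap(\mathbb Z+[0,1/10])$. This function is nondecreasing and subadditive, and $\zeta(u)\le10u$. It equals $1$ on $[0.1,1]$, $2$ on $[1.1,2]$ and $3$ on $[2.1,\infty)$. Put
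\[
 a_n=2^{4^n},\qquad\omega(s)=\sum_{n\ge1}\sqrt{a_n}\,\zeta(s/a_n),\qquad\phi=e^{-\omega}.
\]
Then $\phi$ is nonincreasing, it satisfies \eqref{qphi} and $\phi(u)\phi(v)\le\phi(u+v)$, and $\omega(a_n)=(1+o(1))\sqrt{a_n}$.

Let $x_n=a_n(\theta_1+\theta_2+\theta_3)=a_n(8/5,9/5)$, and fix $R>3$. Three jumps in the directions $\theta_i$ with lengths in $[a_n-1,a_n]$ end in $B(x_n,R)$. Hence
\[
 \bar\nu_1^{\,3*}(B(x_n,R))\ge e^{-(3+o(1))\sqrt{a_n}} .
\]
For large $n$ this ball cannot be reached by jumps along a single line. If two jumps reach it, then their lengths are, up to $O(1)$, equal to $a_n$ times one of the pairs $(8/5,9/5)$, $(1/4,9/4)$, $(1/3,8/3)$. In each case the two values of $\zeta$ add up to $4$. So
\[
 \sum_{k=0}^2\bar\nu_1^{\,k*}(B(x_n,R))\le Ce^{-4\sqrt{a_n}} .
\]
Thus \eqref{small} holds at $t=1$ with $N=\infty$, but fails with $N=2$.

\begin{thebibliography}{99}

\bibitem{BL} R.~F. Bass, D.~A. Levin, Transition probabilities for symmetric jump processes, Trans. Amer. Math. Soc. 354 (2002), 2933--2953.

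\bibitem{BS} K. Bogdan, P. Sztonyk, Estimates of the potential kernel and Harnack's inequality for the anisotropic fractional Laplacian, Studia Math. 181 (2007), 101--123.

\bibitem{CKS} E.~A. Carlen, S. Kusuoka, D.~W. Stroock, Upper bounds for symmetric Markov transition functions, Ann. Inst. H. Poincar\'e Probab. Statist. 23 (1987), 245--287.

\bibitem{CK} Z.-Q. Chen, T. Kumagai, Heat kernel estimates for stable-like processes on $d$-sets, Stochastic Process. Appl. 108 (2003), 27--62.

\bibitem{GPT} N. Gantert, J. Prochno, P. Tuchel, Large deviations for sums of multivariate stretched-exponential random variables: the few-big-jumps principle, arXiv:2602.01168.

\bibitem{GH} P. G{\l}owacki, W. Hebisch, Pointwise estimates for densities of stable semigroups of measures, Studia Math. 104 (1993), 243--258.

\bibitem{GHM} A. Grigor'yan, X. Huang, J. Masamune, On stochastic completeness of jump processes, Math. Z. 271 (2012), 1211--1239.

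\bibitem{Hi} S. Hiraba, Asymptotic behaviour of densities of multi-dimensional stable distributions, Tsukuba J. Math. 18 (1994), 223--246.

\bibitem{HK} C. Houdr\'e, R. Kawai, On layered stable processes, Bernoulli 13 (2007), 252--278.

\bibitem{KS1} K. Kaleta, P. Sztonyk, Estimates of transition densities and their derivatives for jump L\'evy processes, J. Math. Anal. Appl. 431 (2015), 260--282.

\bibitem{KS2} K. Kaleta, P. Sztonyk, Small-time sharp bounds for kernels of convolution semigroups, J. Anal. Math. 132 (2017), 355--394.

\bibitem{Kang} J. Kang, Heat kernel estimates for anisotropic symmetric jump processes, arXiv:2110.04732.

\bibitem{KKK} M. Kassmann, K.-Y. Kim, T. Kumagai, Heat kernel bounds for nonlocal operators with singular kernels, J. Math. Pures Appl. 164 (2022), 1--26.

\bibitem{KW} K.-Y. Kim, L. Wang, Heat kernel bounds for a large class of Markov process with singular jump, arXiv:2006.14111.

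\bibitem{Kn} V. Knopova, Compound kernel estimates for the transition probability density of a L\'evy process in $\mathbb R^n$, arXiv:1310.7081.

\bibitem{KK} V. Knopova, A. Kulik, Intrinsic small time estimates for distribution densities of L\'evy processes, Random Oper. Stoch. Equ. 21 (2013), 321--344.

\bibitem{M} P.-A. Meyer, Renaissance, recollements, m\'elanges, ralentissement de processus de Markov, Ann. Inst. Fourier 25 (1975), 465--497.

\bibitem{FS} M. Pal\"o Forsstr\"om, J.~E. Steif, A formula for hidden regular variation behavior for symmetric stable distributions, Extremes 23 (2020), 667--691.

\bibitem{PT} W.~E. Pruitt, S.~J. Taylor, The potential kernel and hitting probabilities for the general stable process in $R^N$, Trans. Amer. Math. Soc. 146 (1969), 299--321.

\bibitem{R} J. Rosi\'nski, Tempering stable processes, Stochastic Process. Appl. 117 (2007), 677--707.

\bibitem{Sato} K. Sato, L\'evy Processes and Infinitely Divisible Distributions, Cambridge University Press, 1999.

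\bibitem{S} P. Sztonyk, Transition density estimates for jump L\'evy processes, Stochastic Process. Appl. 121 (2011), 1245--1265.

\bibitem{W} T. Watanabe, Asymptotic estimates of multi-dimensional stable densities and their applications, Trans. Amer. Math. Soc. 359 (2007), 2851--2879.

\bibitem{Xu} F. Xu, A class of singular symmetric Markov processes, Potential Anal. 38 (2013), 207--232.

\end{thebibliography}

\end{document}
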